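\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\ngen}{\mathfrak{ng}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{A heat kernel estimate of fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kapovitch and Wilking bounded, in terms of $n$ alone, the number of generators of
a finitely generated subgroup of $\pi_1(M^n)$, where $M^n$ is complete with
nonnegative Ricci curvature. Xu obtained the explicit bound $n^{n^{20n}}$. We give
a short proof of these results, with the bound $e^{40n}$. The tools are the Fisher
information of the heat kernel and the Li--Yau Harnack inequality. No
Gromov--Hausdorff approximation or splitting theory is needed.
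\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A lower curvature bound limits the size of the fundamental group. One measure of
the size of a group $G$ is $\ngen(G)$, the least cardinality of a generating set.
This paper concerns the following question.

\begin{question}
Let $(M^n,g)$ be complete with $Rc\geq 0$. How large can $\ngen(\Gamma)$ be for a
finitely generated subgroup $\Gamma$ of $\pi_1(M^n)$?
\end{question}

In 1968, Milnor \cite{Milnor} showed that such subgroups have polynomial growth,
and conjectured that $\pi_1(M^n)$ itself is finitely generated. Bru\`e, Naber and
Semola \cite{BNS} have since found a counterexample with
$\pi_1(M^7)=\mathbb{Q}/\mathbb{Z}$, so the restriction to finitely generated
subgroups is necessary.

In 1978, Gromov \cite{Gromov} treated nonnegative sectional curvature. He chose
generators one at a time, each as short as possible, and deduced from Toponogov's
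theorem a bound on their number which is exponential in $n$. The Ricci case was
settled in 2011.

\begin{theorem}[Kapovitch and Wilking \cite{KW}]
If $(M^n,g)$ is complete with $Rc\geq 0$, then $\ngen(\Gamma)\leq C(n)$ for every
finitely generated subgroup $\Gamma$ of $\pi_1(M^n)$.
\end{theorem}

Their argument is by contradiction. It uses equivariant Gromov--Hausdorff
convergence and the Cheeger--Colding theory of limit spaces. In 2019, Xu \cite{Xu}
made it effective by working out a quantitative almost splitting theory, and
obtained $C(n)\leq n^{n^{20n}}$. We prove the following.

\begin{theorem}\label{thm main}
If $(M^n,g)$ is complete with $Rc\geq 0$, then every finitely generated subgroup
$\Gamma$ of $\pi_1(M^n)$ satisfies $\ngen(\Gamma)\leq e^{40n}$. In particular
$\ngen(\Gamma)\leq n^{n^{20n}}$.
\end{theorem}

\begin{remark}
The bound is exponential, like Gromov's, and the number $40$ has not been
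optimized. Curvature enters only through the three classical heat kernel estimates
in Theorem \ref{thm heat}. The results of \cite{KW} for negative lower Ricci bounds
are not considered here.
\end{remark}

The proof has three ingredients. The \textbf{first} is a real number
$\theta(x,t)\in[0,n]$, the normalized Fisher information of the heat kernel, which
is nonincreasing in $t$. It plays the role of the number of Euclidean directions at
the scale $\sqrt t$. This quantity and its two properties are known. The Fisher
metric of the heat kernel appears in \cite{ISS}. The upper bound is the reverse
Poincar\'e inequality \cite[Theorem 4.7.2]{BGL}; see also
\cite[Proposition 4.2]{Bamler}. Chow and Koirala \cite{CK} proved the monotonicity
for Ricci flows. Ge \cite{Ge} and Koirala \cite{Koirala} used heat averages of the
Fisher metric, as a count of dimensions, to estimate volume growth. We include a
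proof of the two properties in Part I.

The \textbf{second} ingredient is a gap theorem for covering maps. Passing to a
cover can only increase $\theta$; this is the classical fact that a statistic
cannot gain Fisher information. We show in Part II that unwrapping a short
generator of length $r$ increases an average of $\theta$ at the scale $r$ by a
definite amount. As far as we know, this theorem and its application to fundamental
groups are new.

The \textbf{third} ingredient, in Part III, is the choice of base points. After a
generator has been removed, the remaining group may be generated at a much smaller
scale. Stopping a Brownian motion gives a new base point at which the average of
$\theta$, taken at that smaller scale, has not decreased.

The proof then goes as follows. We remove the last short generator, move the base
point, and repeat. Each round raises a bounded quantity by a fixed amount, so the
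number of rounds is bounded. The plan of moving to smaller scales and new base
points while a dimension increases is that of \cite{KW} and \cite{Xu}. Here the
dimension need not be an integer, and this is why no splitting has to be produced.

\section*{Part I. The Fisher dimension decreases with the scale}

All manifolds are connected. In Part I, $(Y^n,g)$ is complete with $Rc\geq0$. We
write $p_t(x,y)$ for the heat kernel of $\partial_t-\Delta$, $P_t$ for the heat
semigroup, and $X_t$ for the Brownian motion with generator $\Delta$.

\begin{definition}
The \textbf{Fisher dimension} of $Y$ at $x\in Y$ and $t>0$ is
\[
\theta(x,t)=2t\int_Y\frac{|\nabla_xp_t(x,y)|^2}{p_t(x,y)}\,dy .
\]
\end{definition}

For example, $\theta\equiv n$ on $\mathbb{R}^n$. The result of this part is the
following.

\begin{theorem}\label{thm monotone}
We have $0\leq\theta(x,t)\leq n$, and $\theta(x,t)$ is nonincreasing in $t$.
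\end{theorem}

\section{Classical estimates of the heat kernel}

We use the following facts. The first is a consequence of Laplacian comparison
\cite[Chapters 3 and 4]{Hsu}. The second is Bakry's gradient estimate
\cite[Chapter 3]{BGL}. The third is the Li--Yau Harnack inequality
\cite[Theorem 2.2]{LY}.

\begin{theorem}\label{thm heat}
On $Y$ the following hold.
\begin{enumerate}
\item[(I)] $P_t1=1$ and $\int_Yd(x,y)^2p_t(x,y)\,dy\leq2nt$.
\item[(II)] $|\nabla P_tf|^2\leq P_t|\nabla f|^2$ if $f$ is smooth and $f$,
$|\nabla f|$ are bounded.
\item[(III)] For $0<s<t$ and $x,z,y\in Y$,
\[
p_s(x,y)\leq\Big(\frac ts\Big)^{\frac n2}
\exp\Big(\frac{d(x,z)^2}{4(t-s)}\Big)\,p_t(z,y).
\]
\end{enumerate}
\end{theorem}

Apply (III) at the times $t,2t$ and integrate over $z\in B_{\sqrt t}(x)$. Together
with (I) and the symmetry of $p_t$, this gives
\begin{equation}\label{eq bounded}
\sup_{y\in Y}p_t(x,y)\leq
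\frac{2^{n/2}e^{1/4}}{\mathrm{Vol}\big(B_{\sqrt t}(x)\big)} .
\end{equation}
We also need Duhamel's formula. If $\phi$ is smooth and bounded on $Y\times[a,b]$
and $q=(\Delta-\partial_t)\phi\geq0$, then
\begin{equation}\label{eq Duhamel}
P_{b-a}[\phi(\cdot,a)](x)-\phi(x,b)=\int_a^bP_{b-t}[q(\cdot,t)](x)\,dt .
\end{equation}
To see this, apply It\^o's formula to $\phi(X_\tau,b-\tau)$, stopped on leaving
$B_R(x)$, and let $R\to\infty$. By (I) there is no explosion, so bounded
convergence applies to $\phi$ and monotone convergence to $q$.

Finally, by interior parabolic estimates, a locally bounded series of nonnegative
solutions of the heat equation converges in $C^\infty_{loc}$. This justifies the
differentiation of sums and integrals of heat kernels below.

\section{Monotonicity of the Fisher dimension}

\begin{proof}[Proof of Theorem \ref{thm monotone}]
Fix $x$ and a unit vector $\xi\in T_xY$, and let
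\[
J(t)=\int_Y\frac{(\partial_\xi p_t(x,y))^2}{p_t(x,y)}\,dy .
\]
It suffices to prove that $2tJ(t)$ is at most $1$ and nonincreasing, and then to
sum over an orthonormal basis. By duality in $L^2(p_t(x,y)\,dy)$, the number $J(t)$
is the least constant in $[0,\infty]$ such that
\begin{equation}\label{eq dual}
\big(\partial_\xi P_tf(x)\big)^2\leq J(t)\,P_t(f^2)(x)
\qquad\text{for all }f\in C_c^\infty(Y).
\end{equation}

Fix $f\in C_c^\infty(Y)$ and $t>0$, and put $m=P_tf(x)$. For $0<s\leq t$, formula
\eqref{eq Duhamel} with $\phi(\cdot,\tau)=(P_\tau f)^2$ gives
\[
\Lambda(s):=P_s\big[(P_{t-s}f-m)^2\big](x)
=2\int_0^sP_\sigma\big[|\nabla P_{t-\sigma}f|^2\big](x)\,d\sigma .
\]
By (II) the integrand is nondecreasing in $\sigma$. Therefore
\begin{equation}\label{eq convex}
2t\,|\nabla P_tf|^2(x)\leq\frac ts\Lambda(s)\leq\Lambda(t)\leq P_t(f^2)(x).
\end{equation}
Comparing the two ends with \eqref{eq dual}, we get $2tJ(t)\leq1$. Next,
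\[
\partial_\xi P_tf(x)=\int_Y\partial_\xi p_s(x,y)\,\big(P_{t-s}f(y)-m\big)\,dy .
\]
The Cauchy--Schwarz inequality and \eqref{eq convex} yield
\[
\big(\partial_\xi P_tf(x)\big)^2\leq J(s)\Lambda(s)
\leq\frac st\,J(s)\,P_t(f^2)(x).
\]
By \eqref{eq dual} again, $tJ(t)\leq sJ(s)$.
\end{proof}

\section*{Part II. A short generator produces a dimension gap}

From now on $(N^n,g)$ is complete with $Rc\geq0$, and $\Gamma$ acts on $N$ freely,
properly discontinuously and by isometries. The symbols $p_t$, $P_t$, $X_t$ refer
to $N$. For a subgroup $H\subset\Gamma$, the quotient $N/H$ is again complete with
$Rc\geq0$. Let $\theta_H$ be its Fisher dimension, lifted to $N\times(0,\infty)$.

\begin{definition}
The \textbf{averaged Fisher dimension} of $H$ at $x\in N$ and $s>0$ is
\[
\Psi_H(x,s)=\int_s^{3s}P_{4s}[\theta_H(\cdot,t)](x)\,\frac{dt}t .
\]
\end{definition}

By Theorem \ref{thm monotone},
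\begin{equation}\label{eq budget}
0\leq\Psi_H\leq n\log3 .
\end{equation}
The result of this part is the following.

\begin{theorem}[Gap Theorem]\label{thm gap}
Let $K\subset H$ be subgroups of $\Gamma$, let $\gamma\in H\setminus K$ and
$x\in N$, and put $r=d(x,\gamma x)$. Assume that $K$ contains every $h\in H$ with
$d(x,hx)<r$. Then for $s=\frac{r^2}{64n}$,
\[
\Psi_K(x,s)\geq\Psi_H(x,s)+c_n,\qquad\text{where }
c_n=\tfrac3{64}\,2^{-n}e^{-36n}.
\]
\end{theorem}

\section{Fisher dimension of covering spaces}

Fix subgroups $K\subset H$ and $x\in N$. We do not assume that $K$ is normal or of
finite index. Let
\[
A=\{y\in N:\ d(y,x)<d(y,hx)\text{ for all }h\in H\setminus\{e\}\}
\]
be the Dirichlet domain. The sets $hA$, $h\in H$, are disjoint. They cover $N$ up
to a null set, because the remaining points project into the cut locus of the image
of $x$ in $N/H$.

Brownian motion on $N$ projects to Brownian motion on each quotient. So the heat
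kernels of $N/K$ and $N/H$ lift to
\[
u_y(z,t)=\sum_{k\in K}p_t(z,ky),\qquad v_y(z,t)=\sum_{h\in H}p_t(z,hy).
\]
Both solve the heat equation in $(z,t)$, and all gradients below are taken in $z$.
The function $v_y$ is $H$-invariant in $z$. Moreover $0<u_y\leq v_y$ and
$\int_Av_y\,dy=1$.

\begin{lemma}\label{lem cover}
The difference $D=\theta_K-\theta_H$ satisfies
\[
D(z,t)\geq2t\int_Av_y\Big|\nabla\frac{u_y}{v_y}\Big|^2(z,t)\,dy\geq0 .
\]
\end{lemma}

\begin{proof}
Write $H=\bigsqcup_jKh_j$ with $h_1=e$, so that $\bigcup_jh_jA$ is a fundamental
domain for $K$. For $y\in A$ put $w_j=u_{h_jy}$ and $v=v_y$. Then $v=\sum_jw_j$,
and $D/2t$ is the integral over $y\in A$ of
\[
\sum_j\frac{|\nabla w_j|^2}{w_j}-\frac{|\nabla v|^2}v
=\sum_jw_j\Big|\frac{\nabla w_j}{w_j}-\frac{\nabla v}v\Big|^2 .
\]
The term $j=1$ on the right equals $\frac{v^2}{u_y}|\nabla(u_y/v)|^2$, which is at
least $v|\nabla(u_y/v)|^2$.
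\end{proof}

\section{Proof of the Gap Theorem}

Let $KA=\bigcup_{k\in K}kA$. The idea is that the smoothed characteristic function
\[
U=P_s\one_{KA}=\int_Au_y(\cdot,s)\,dy
\]
distinguishes $x$ from $\gamma x$, while a small $D$ would force $U$ to be nearly
$H$-invariant. Since $r^2=64ns$, estimate (I) and Chebyshev's inequality give
\begin{equation}\label{eq mass}
P_{2s}\one_{B_{r/2}(z)}(z)\geq1-\frac{4ns}{r^2/4}=\frac34
\qquad\text{for all }z\in N.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm gap}]
\textbf{Step (1)}. We show that every bounded $H$-invariant Borel function $W$
satisfies
\begin{equation}\label{eq far}
P_{2s}\big[(U-W)^2\big](z)\geq\tfrac1{16}\,2^{-n/2}e^{-36n}
\qquad\text{for all }z\in B_{r/2}(x).
\end{equation}

If $h\in H$ and $y\in hA\cap B_{r/2}(x)$, then $d(y,hx)\leq d(y,x)<r/2$. Hence
$d(x,hx)<r$, and $h\in K$. Up to null sets we therefore have
$B_{r/2}(x)\subset KA$ and $B_{r/2}(\gamma x)\subset\gamma KA$. The sets $KA$ and
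$\gamma KA$ are disjoint, as $\gamma\notin K$. Now $P_sU=P_{2s}\one_{KA}$, so
\eqref{eq mass} gives
\[
P_sU(x)\geq\tfrac34,\qquad P_sU(\gamma x)\leq\tfrac14 .
\]
On the other hand $P_sW(x)=P_sW(\gamma x)$. Thus $|P_s(U-W)(x')|\geq\frac14$ for
some $x'\in\{x,\gamma x\}$, and so $P_s[(U-W)^2](x')\geq\frac1{16}$. For
$z\in B_{r/2}(x)$ we have $d(x',z)\leq\frac32r$, that is,
$d(x',z)^2/4s\leq36n$. Then \eqref{eq far} follows from (III).

\textbf{Step (2)}. Define the nonnegative function
\[
G(z)=\int_s^{3s}P_{3s-t}[D(\cdot,t)](z)\,\frac{dt}t .
\]
We show that for each $z\in N$ there is a bounded $H$-invariant $W$ with
\begin{equation}\label{eq near}
G(z)\geq P_{2s}\big[(U-W)^2\big](z).
\end{equation}

Fix $z$. For $y\in A$ put
\[
a(y)=\frac{u_y(z,3s)}{v_y(z,3s)}\in(0,1],\qquad
\phi_y=\frac{\big(u_y-a(y)v_y\big)^2}{v_y}.
\]
Then $\phi_y(z,3s)=0$. Also $0\leq\phi_y\leq v_y$, so $\phi_y$ is bounded on
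$N\times[s,3s]$ by \eqref{eq bounded} applied to $N/H$. Since $u_y$ and $v_y$ solve
the heat equation, direct differentiation gives
\[
(\Delta-\partial_t)\phi_y=2v_y\Big|\nabla\frac{u_y}{v_y}\Big|^2 .
\]
Apply \eqref{eq Duhamel} to $\phi_y$ on $[s,3s]$, integrate over $y\in A$, and use
Lemma \ref{lem cover}. All integrands are nonnegative, and we obtain
\[
P_{2s}\Big[\int_A\phi_y(\cdot,s)\,dy\Big](z)\leq G(z).
\]
The function $W=\int_Aa(y)v_y(\cdot,s)\,dy$ is $H$-invariant with values in
$[0,1]$. By the Cauchy--Schwarz inequality and $\int_Av_y\,dy=1$,
\[
(U-W)^2=\Big(\int_A\big(u_y-a(y)v_y\big)(\cdot,s)\,dy\Big)^2
\leq\int_A\phi_y(\cdot,s)\,dy .
\]
This proves \eqref{eq near}.

\textbf{Step (3)}. By \eqref{eq far} and \eqref{eq near},
$G\geq\frac1{16}2^{-n/2}e^{-36n}$ on $B_{r/2}(x)$. By \eqref{eq mass},
\[
\tfrac3{64}\,2^{-n/2}e^{-36n}\leq P_{2s}G(x)
=\int_s^{3s}P_{5s-t}[D(\cdot,t)](x)\,\frac{dt}t .
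\]
In this integral $2s\leq5s-t\leq4s$, so (III) gives
$p_{5s-t}(x,\cdot)\leq2^{n/2}p_{4s}(x,\cdot)$. As $D\geq0$, the integral is at most
$2^{n/2}\big(\Psi_K(x,s)-\Psi_H(x,s)\big)$, and the theorem follows.
\end{proof}

\section*{Part III. Generators of covering groups}

\section{Change of base point and induction on generators}

For a finitely generated subgroup $H\subset\Gamma$ and $x\in N$, let $\rho_H(x)$ be
the least $r\geq0$ such that $\{h\in H:d(x,hx)\leq r\}$ generates $H$. The minimum
exists because only finitely many elements move $x$ by less than a given distance.
The function $\rho_H$ is $2$-Lipschitz, since each $d(\cdot,h\,\cdot)$ is. If
$H\neq\{e\}$ it is positive, since the action is free. Put
\[
s_H(x)=\frac{\rho_H(x)^2}{64n}.
\]
The next lemma lowers the scale to one at which the Gap Theorem applies.

\begin{lemma}\label{lem move}
Let $H\neq\{e\}$ be finitely generated, and let $s\geq s_H(x)$. Then there is
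$x'\in N$ with $\Psi_H\big(x',s_H(x')\big)\geq\Psi_H(x,s)$.
\end{lemma}

\begin{proof}
Let $f_\sigma=\int_1^3\theta_H(\cdot,\lambda\sigma)\frac{d\lambda}\lambda$, so that
$\Psi_H(\cdot,\sigma)=P_{4\sigma}f_\sigma$. By Theorem \ref{thm monotone},
$f_\sigma$ is bounded and nonincreasing in $\sigma$. Start the Brownian motion at
$x$, and let
\[
T=\inf\{\tau\geq0:\ 4s-\tau\leq4s_H(X_\tau)\}.
\]
Since $s_H$ is continuous and positive and $s\geq s_H(x)$, almost surely $T<4s$ and
$4s-T=4s_H(X_T)$. In particular $s_H(X_T)\leq s$. The strong Markov property and
the monotonicity of $f_\sigma$ give
\[
\Psi_H(x,s)=\mathbb{E}\big[f_s(X_{4s})\big]
=\mathbb{E}\big[(P_{4s-T}f_s)(X_T)\big]
\leq\mathbb{E}\big[\Psi_H\big(X_T,s_H(X_T)\big)\big].
\]
So some value $x'$ of $X_T$ has the required property.
\end{proof}

\begin{theorem}\label{thm covering}
Let $N^n$ be complete with $Rc\geq0$, and let $\Gamma$ be a finitely generated
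group acting on $N$ freely, properly discontinuously and by isometries. Then
$\ngen(\Gamma)\leq e^{40n}$.
\end{theorem}

\begin{proof}
Call $(H,x,s)$ \emph{admissible} if $H\subset\Gamma$ is a finitely generated
subgroup, $x\in N$, $s>0$ and $s\geq s_H(x)$.

\textbf{Step (1)}. Let $(H,x,s)$ be admissible with $H\neq\{e\}$. We find an
admissible $(K,x',s')$ and $\gamma\in H$ such that
\begin{equation}\label{eq step}
H=\langle K,\gamma\rangle,\qquad\Psi_K(x',s')\geq\Psi_H(x,s)+c_n .
\end{equation}

Take $x'$ from Lemma \ref{lem move} and put $s'=s_H(x')$. List the nontrivial
elements $h_1,h_2,\dots$ of $H$ so that $d(x',h_ix')$ is nondecreasing, and let $k$
be the least index with $H=\langle h_1,\dots,h_k\rangle$. Set
\[
K=\langle h_1,\dots,h_{k-1}\rangle,\qquad\gamma=h_k,\qquad r=d(x',\gamma x').
\]
Then $\gamma\notin K$, and $K$ contains every $h\in H$ with $d(x',hx')<r$. Hence
$\rho_K(x')\leq r=\rho_H(x')$. So $s'=r^2/64n$, and $(K,x',s')$ is admissible.
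Theorem \ref{thm gap} gives $\Psi_K(x',s')\geq\Psi_H(x',s')+c_n$, and
\eqref{eq step} follows from the choice of $x'$.

\textbf{Step (2)}. Start from any admissible $(\Gamma,x,s)$, and repeat Step (1) as
long as the group is nontrivial. By \eqref{eq budget} and \eqref{eq step}, the
trivial group is reached after $m$ rounds, where $mc_n\leq n\log3$. The $m$
elements $\gamma$ removed along the way generate $\Gamma$. Since
$24n\leq(e^4/2)^n$, we conclude that
\[
\ngen(\Gamma)\leq\frac{n\log3}{c_n}\leq24n\,2^ne^{36n}\leq e^{40n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Apply Theorem \ref{thm covering} to the action of $\Gamma$ on the universal cover
of $M^n$ by deck transformations. For $n\geq2$ we have $e^{40n}\leq n^{n^{20n}}$.
For $n=1$ the group is cyclic, so the second bound holds as well.
\end{proof}

\end{document}
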